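\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\Z{{\mathbb Z}}
\def\hD{\widehat{\mathbf 1}_{\mathcal D}}

\begin{document}

\title[Polynomial values with preassigned digits]{Polynomial values with a positive proportion of preassigned digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer polynomial $f$ of degree at least two with positive leading coefficient, and in every base, we count asymptotically the integers $n$, and the primes $p$, for which a small positive proportion of the digits of $f(n)$, or of $f(p)$, take given values at given positions. Results of this kind were known for the primes themselves (Bourgain, Swaenepoel) and for the squares (Swaenepoel). For squares we also enlarge the admissible proportion, which now tends to $1/7$ as the base grows. For sets of positions that are not concentrated we reach $1/4$, which is best possible.
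\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix a base $g\ge2$, let $K$ be a large integer and put $X=g^K$. Write each integer $0\le m<X$ as $m=\sum_{j<K}\varepsilon_j(m)g^j$ with $0\le\varepsilon_j(m)<g$. Given a set of positions $\cA\subseteq\{0,\ldots,K-1\}$ and digits $z_j$, $j\in\cA$, let
$$
\cD=\{0\le m<X:\ \varepsilon_j(m)=z_j\text{ for all } j\in\cA\},
$$
so that $\#\cD=g^{K-\#\cA}$. The problem of preassigned digits asks how large $\cA$ can be if a given sequence is to meet every such $\cD$ as often as local considerations predict.

For the primes, Harman and K\'atai~\cite{HK} could take $\#\cA$ almost as large as $K^{1/2}$. Bourgain~\cite{Bou} reached $\#\cA\le cK$ with a constant $c>0$ in base $2$, and Swaenepoel~\cite{Sw1} did so in every base, with explicit values of $c$. For squarefree numbers in base $2$, Dietmann, Elsholtz and Shparlinski~\cite{DES} allow any $c<2/5$.

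The values of a polynomial of degree $d\ge2$ form a much thinner sequence. Swaenepoel~\cite{Sw2} has obtained a positive proportion for the squares. Her constants are roughly $0.005$ for $g=2$ and $0.016$ for $g=10$ (these two figures are quoted from memory and serve only for comparison). For polynomials of arbitrary degree, Maynard~\cite{May} has counted values with a missing digit, and the sum of digits is treated in~\cite{DMR,DMuR}. In these works the base has to be large in terms of the degree. We know of no result that preassigns a positive proportion of the digits, at arbitrary positions, for the cubes or for the squares of primes.

\subsection{Our results}

Here we solve the problem in all degrees and all bases, both for integer and for prime arguments.

Let $f\in\Z[x]$ have degree $d\ge2$ and a positive leading coefficient. Let $\langle m\rangle$ be the least non-negative residue of $m$ modulo $X$. We compare the counting functions
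$$
R(\cD)=\sum_{\substack{n\ge1\\ f(n)\in\cD}}f'(n),\qquad
R^*(\cD)=\sum_{\substack{p\text{ prime}\\ f(p)\in\cD}}f'(p)\log p
$$
with their local counterparts
\begin{align*}
M(\cD)&=\#\{0\le n<X:\ \langle f(n)\rangle\in\cD\},\\
M^*(\cD)&=\frac g{\varphi(g)}\,\#\{0\le n<X:\ \gcd(n,g)=1,\ \langle f(n)\rangle\in\cD\}.
\end{align*}
The weight $f'(n)$ compensates for the gaps between consecutive values of $f$.

\begin{theorem}\label{thm:main}
There are $c>0$ and $\delta>0$, depending only on $d$ and $g$, such that
\begin{align}
R(\cD)&=\left(1+O(K^{-\delta})\right)M(\cD)+O\left(\#\cD\,X^{-\delta}\right),\label{eq:int}\\
R^*(\cD)&=\left(1+O(K^{-\delta})\right)M^*(\cD)+O\left(\#\cD\,X^{-\delta}\right)\label{eq:prime}
\end{align}
for all sets $\cA$ with $\#\cA\le cK$ and all digits $z_j$. In~\eqref{eq:int} one can take $c=c_0/(d^3\log d)$, where $c_0>0$ depends only on $g$.
\end{theorem}

No hypothesis on the digits is needed, since the congruence obstructions are recorded by the main terms. There are none if a bounded number of final digits are left free.

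\begin{cor}\label{cor:exist}
There is an integer $j_0=j_0(f,g)$ with the following property. Let $K$ be large, $\cA\subseteq\{j_0,\ldots,K-1\}$ and $\#\cA\le cK/2$, with $c$ as in~\eqref{eq:prime}. Then, whatever the digits $z_j$ are, there are $\gg X^{1/d}g^{-\#\cA}/K$ primes $p$ with $f(p)\in\cD$.
\end{cor}

For squares we give a more precise result. For $t>0$ put
\begin{equation}\label{eq:kappa}
\kappa(t)=t\left(1+\frac1{\log g}\log\left(\frac54+\frac{2\log g}{\pi t}\right)\right).
\end{equation}
This function is increasing, exceeds $t$, and tends to $0$ with $t$. For fixed $t$ it tends to $t$ as $g\to\infty$. We measure the size of $\cA$ by
$$
\Delta(\cA)=\max_{1\le L\le K}\ \min_{0\le i\le K-L}\frac{\#(\cA\cap[i,i+L))}{L}.
$$
Thus $\Delta(\cA)\ge\#\cA/K$, with equality if for every $L$ some $L$ consecutive positions contain no more than their share of $\cA$.

\begin{theorem}\label{thm:squares}
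Let $\kappa(t)<1/4$. There is $\delta=\delta(g,t)>0$ such that
\begin{equation}\label{eq:squares}
\sum_{\substack{n\ge1,\ n^2\in\cD\\ \gcd(n,g)=1}}2n
=\sum_{\substack{0\le n<X,\ \langle n^2\rangle\in\cD\\ \gcd(n,g)=1}}1+O\left(\#\cD\,K^{-\delta}\right)
\end{equation}
whenever $\Delta(\cA)\le t$, and in particular whenever $\#\cA\le tK/(2-t)$. On the other hand, for every $g$ and every $t>1/4$, the formula~\eqref{eq:squares} fails along a sequence of sets $\cD$ with $\Delta(\cA)\le t$.
\end{theorem}

If the last three digits are prescribed to be those of a square coprime to $g$, then the coprimality conditions in~\eqref{eq:squares} are automatic and the main term is at least $\#\cD$. The following values, rounded down, are admissible; the last column gives the limits.
$$
\begin{array}{c|ccccc}
g&2&3&10&2^{32}&\to\infty\\ \hline
t&0.061&0.080&0.116&0.209&1/4\\
t/(2-t)&0.031&0.041&0.061&0.116&1/7
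\end{array}
$$

Theorem~\ref{thm:main} rests on a general criterion whose hypotheses do not mention digits. Let $\cF(Q)$ be the set of reduced fractions $a/q\in[0,1)$ with $q\le Q$ and $\gcd(q,g)=1$.

\begin{theorem}\label{thm:crit}
Fix $0<\sigma\le\gamma\le1/40$, $0<\tau\le1$ and $c>0$ with $\kappa(4c)\le\min\{\sigma/2,\tau/4\}$. Put
$$
J=\lfloor\gamma K\rfloor,\qquad P=2^J,\qquad H=g^{K-5J}.
$$
Let $\nu,\rho:\Z\to[0,\infty)$, where $\nu$ is supported on $[0,X)$, while $\rho$ has period $g^J$ and is $O(g^J)$. Assume the following.
\begin{itemize}
\item[(A)] $\sum_{m\in\cI}\nu(m)\ll K\,\#\cI$ for each interval $\cI$ with $\#\cI\ge g^{K-10J}$.
\item[(B)] $\widehat\nu(\theta)\ll X^{1-\sigma}$ if $\|r\theta\|>P/X$ for all integers $1\le r\le P$.
\item[(C)] For each interval $\cI\subseteq[0,X)$ with $\#\cI=H$, each $b\in\Z$ and each $a/q\in\cF(P)$,
$$
\frac{g^J}H\sum_{\substack{m\in\cI\\ m\equiv b\bmod g^J}}\nu(m)e\left(\frac{am}q\right)=
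\begin{cases}
(1+O(K^{-1}))\rho(b),&q=1,\\
O(q^{-\tau}\rho(b)),&q>1.
\end{cases}
$$
\end{itemize}
Then for $\#\cA\le cK$ we have
$$
\sum_{m\in\cD}\nu(m)=\left(1+O(K^{-\tau/6})\right)\sum_{m\in\cD}\rho(m)+O\left(\#\cD\,X^{-\sigma/4}\right).
$$
\end{theorem}

\begin{remark}
The use of the circle method, with an $L^1$-bound for the Fourier transform of $\cD$ and bounds at Farey fractions, comes from Bourgain~\cite{Bou} and Swaenepoel~\cite{Sw1,Sw2}. Lemmas~\ref{lem:L1} and~\ref{lem:farey} are versions of their estimates. The wide zero-free region for moduli $g^J$ is also used in~\cite{Bou,Sw1}. In Theorem~\ref{thm:crit} all major arcs are handled together, by averaging $\nu$ along short progressions of difference $g^J$. This separates the middle digits from those at the two ends, so the singular points of $f$ modulo powers of $g$ never have to be examined.
\end{remark}

\begin{remark}\label{rem:limit}
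Section~\ref{sec:sharp} shows that~\eqref{eq:int} is false for $f(x)=x^d$ and any $c>1/(2d)$. We do not determine the true order of $c$ as $d\to\infty$. Likewise, if only $\#\cA$ is restricted, the limiting proportion for squares is only located between $1/7$ and $1/4$.
\end{remark}

\subsection{Notation}

We write $e(x)=\exp(2\pi ix)$, and $\|x\|$ for the distance from $x$ to $\Z$. The constants in $O$ and $\ll$ may depend on $f$, $g$ and the fixed real parameters, but never on $K$, $\cA$ or the digits. Throughout, $K$ is sufficiently large. For a finitely supported function $\nu$ on $\Z$, put $\widehat\nu(\theta)=\sum_m\nu(m)e(m\theta)$. For an integer $T\ge1$ and a set of positions $\cJ$, let
$$
D_T(\theta)=\frac1T\sum_{0\le h<T}e(h\theta),\qquad
\Phi_\cJ(\theta)=\prod_{j\in\cJ\setminus\cA}\left|D_g(g^j\theta)\right|.
$$
The indicator function of $\cD$ then satisfies $|\hD(\theta)|=\#\cD\,\Phi_{[0,K)}(\theta)$.

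\section{Proof of Theorem~\ref{thm:main}}

In this section we take for granted Theorem~\ref{thm:crit} and the bound
\begin{equation}\label{eq:L1}
\sum_{h\bmod X}\left|\hD(h/X)\right|+X\int_0^1\left|\hD(\theta)\right|d\theta\ll\#\cD\,X^{\kappa(t)}
\end{equation}
for $\#\cA\le tK$. Both are established in Section~\ref{sec:crit}.

We prove~\eqref{eq:int} and~\eqref{eq:prime} together. In the \emph{integer case} let $w(n)=\lambda(n)=1$ and $\omega=1/(d(d-1))$. In the \emph{prime case} let $\omega=4^{1-d}$, let $w(n)=\log n$ for prime $n$, and let $\lambda(n)=g/\varphi(g)$ for $\gcd(n,g)=1$; both functions are zero elsewhere. In either case $d\omega\le1$, and we set $\tau=1/(2d)$.

\subsection{Preparations}

\begin{lemma}\label{lem:complete}
Let $\gcd(a,q)=1$, and let $\chi$ be a Dirichlet character modulo $q$ or the constant function $1$. Then
$$
\sum_{n\bmod q}\chi(n)e(af(n)/q)\ll\varphi(q)q^{-\tau}.
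$$
\end{lemma}

\begin{proof}
Let $q=p^k$. If $f$ is not a constant polynomial modulo $p$, the sum is $O(q^{1-1/(d+1)})$, by Hua's bound~\cite[Theorem~7.1]{Vau} for the function $1$ and by the bound of Cochrane and Zheng~\cite{CZ} for characters. For the finitely many other $p$, write $f-f(0)=p^sf_1$ with $s$ maximal. For $k>s$ the sum either vanishes or has the absolute value of $p^s$ times a sum of the same kind for $f_1$ modulo $p^{k-s}$, so the same bound holds. For general $q$ the Chinese remainder theorem gives $O(q^{1-1/(d+1)+\varepsilon})$, and $1/(d+1)>\tau$.
\end{proof}

\begin{lemma}\label{lem:weyl}
Let $F$ be a real polynomial of degree $d$ whose leading coefficient $\vartheta$ satisfies $|\vartheta-a/q|<q^{-2}$ with $\gcd(a,q)=1$. Then for $y\ge1$ and any $\varepsilon>0$,
$$
\sum_{n\le y}w(n)e(F(n))\ll y^{1+\varepsilon}\left(q^{-1}+y^{-1/2}+qy^{-d}\right)^\omega,
$$
where the implied constant depends only on $d$ and $\varepsilon$.
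\end{lemma}

\begin{proof}
In the integer case this follows from Weyl's inequality if $d=2$, and from the sharp form~\cite{BDG} of Vinogradov's mean value theorem if $d\ge3$; see~\cite[Theorem~5]{BouV}. The prime case is due to Harman~\cite[Theorem~1]{Har}.
\end{proof}

Let $\cZ(r,Z)$ be the multiset of zeros $\xi$ with $\Re\,\xi\ge1/2$ and $|\Im\,\xi|\le Z$ of all the Dirichlet $L$-functions modulo $r$.

\begin{lemma}\label{lem:zeros}
Let $r\ge1$ and $Z\ge2$.
\begin{itemize}
\item[(i)] There is an absolute constant $c_1\ge1$ such that, for $0\le\eta\le1/2$, the number of $\xi\in\cZ(r,Z)$ with $\Re\,\xi\ge1-\eta$ is $O((rZ)^{c_1\eta})$.
\item[(ii)] If $r$ is a power of $g$ and $rZ\le X$, then $1-\Re\,\xi\gg(K\log K)^{-3/4}$ for all $\xi\in\cZ(r,Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part~(i) is Linnik's density theorem~\cite[Chapter~18]{IK}. Iwaniec~\cite[Theorem~2]{Iwa} proves~(ii), from Postnikov's polynomial expansion of characters and Vinogradov's method, with the possible exception of a real zero of a real character. The conductor of a real character modulo $r$ divides $8g$, so such a zero is bounded away from $1$.
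\end{proof}

\subsection{Verifying the hypotheses}

Take $\gamma=1/(20d)$ in the integer case and $\gamma=1/(50c_1d)$ in the prime case. Define $\sigma$ and $c$ by
$$
\sigma=\frac{\omega\gamma\log2}{2\log g},\qquad \kappa(4c)=\sigma/2,
$$
and note that $\sigma/2\le\tau/4$. With $J,P,H$ as in Theorem~\ref{thm:crit}, we have
\begin{equation}\label{eq:P}
P^{-\omega}\ll X^{-2\sigma},\qquad P^{-\tau}\ll X^{-\sigma}.
\end{equation}
In the integer case $\sigma$ is of order $d^{-3}$ for fixed $g$. Since $\kappa(t)\ll t\log(2/t)$ for $t\le1$, this gives the stated size of $c$.

Let $N\asymp X^{1/d}$ be the largest real solution of $f(N)=X$. Then $g^{10J}\ll N^{1/2}$, and $f,f',f''$ are positive on $[N^{1/2},\infty)$. Put
$$
\nu(f(n))=w(n)f'(n)\qquad(N^{1/2}<n<N),
$$
let $\nu$ vanish elsewhere, and put
$$
\rho(m)=\sum_{\substack{n\bmod g^J\\ f(n)\equiv m\bmod g^J}}\lambda(n).
$$

\emph{Hypothesis} (A). Since $w(n)\ll K$ and $f'(n)\le f(n+1)-f(n)$, the sum in~(A) is $O(K(\#\cI+N^{d-1}))$. This suffices, as $N^{d-1}\ll g^{K-10J}$.

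\emph{Hypothesis} (B). Let $a_d$ be the leading coefficient of $f$. Dirichlet's theorem gives coprime $a,q$ with $1\le q\le X/P$ and $|qa_d\theta-a|<P/X$. For $\theta$ as in~(B) this forces $a_dq>P$. As $d\omega\le1$, Lemma~\ref{lem:weyl} yields
$$
\max_{y\le N}\left|\sum_{n\le y}w(n)e(\theta f(n))\right|\ll N^{1+\varepsilon}P^{-\omega}.
$$
Now~(B) follows by partial summation and~\eqref{eq:P}.

\emph{Hypothesis} (C). Let $\cI=[m_0,m_0+H)$, and let $\cY$ be the interval of real $y\in(N^{1/2},N)$ with $m_0\le f(y)<m_0+H$. Then
$$
\int_\cY f'(y)\,dy=H+O(X^{1/2}).
$$
For a residue class $n_0$ modulo $g^J$, put
$$
U=\sum_{\substack{n\in\cY\\ n\equiv n_0\bmod g^J}}w(n)f'(n)e(af(n)/q).
$$
On summing over the classes with $f(n_0)\equiv b\bmod g^J$, we see that it is enough to prove
\begin{equation}\label{eq:U}
\frac{g^J}HU=\begin{cases}(1+O(K^{-1}))\lambda(n_0),&q=1,\\ O(q^{-\tau}\lambda(n_0)),&q>1.\end{cases}
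\end{equation}
Let $r=g^Jq\le g^{2J}$.

In the integer case, the sum of the increasing function $f'$ over the integers of $\cY$ in one class modulo $r$ equals $H/r+O(N^{d-1})$. Therefore
$$
\frac{g^J}HU=\frac1q\sum_{n\bmod q}e(af(n)/q)+O\left(rN^{d-1}/H\right).
$$
The error is $O(g^{-3J})$, and Lemma~\ref{lem:complete} gives~\eqref{eq:U}.

In the prime case all primes in $\cY$ are coprime to $r$, so we may assume that $\gcd(n_0,g)=1$. Then
$$
U=\sum_{\chi\bmod r}B(\chi)\sum_{p\in\cY}\chi(p)f'(p)\log p,
$$
where, by the Chinese remainder theorem and Lemma~\ref{lem:complete},
$$
B(\chi)=\frac1{\varphi(r)}\sum_{\substack{n\bmod r\\ n\equiv n_0\bmod g^J}}\overline\chi(n)e(af(n)/q)\ll q^{-\tau}g^{-J}.
$$
Let $Z=g^{10J}\le N^{1/2}$. Let $\delta_\chi$ be $1$ for the principal character $\chi_0$ and $0$ otherwise. For $N^{1/2}\le y\le N$, the explicit formula~\cite[Proposition~5.25]{IK} gives
$$
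\sum_{p\le y}\chi(p)\log p=\delta_\chi y-\sum_\xi\frac{y^\xi}\xi+O\left(NK^2/Z\right),
$$
where $\xi$ runs over the zeros of $L(s,\chi)$ counted in $\cZ(r,Z)$. Here the prime powers and the zeros with $\Re\,\xi<1/2$ contribute $O(N^{1/2}K^2)$, which has been absorbed in the error term. By partial summation,
$$
\sum_{p\in\cY}\chi(p)f'(p)\log p=\delta_\chi H+O\left(H\sum_\xi N^{(\Re\,\xi-1)/2}+XK^2/Z\right).
$$
Since $rXK^2/Z\le HK^2g^{-3J}$, we arrive at
\begin{equation}\label{eq:UE}
\frac{g^J}HU=g^JB(\chi_0)+O\left(q^{-\tau}(E+K^{-1})\right),
\end{equation}
where
$$
E=\sum_{\xi\in\cZ(r,Z)}N^{(\Re\,\xi-1)/2}.
$$

Our choice of $\gamma$ gives $(rZ)^{c_1}\le g^{12c_1J}\le N^{1/4}$. Suppose that $\Re\,\xi\le1-\eta_0$ throughout $\cZ(r,Z)$. Dividing the zeros into vertical strips of width $1/\log N$ and applying Lemma~\ref{lem:zeros}(i), we get
$$
E\ll\sum_{j\ge0}N^{-(\eta_0+j/\log N)/4}\ll N^{-\eta_0/4}.
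$$
For $q>1$ we take $\eta_0=0$. For $q=1$, Lemma~\ref{lem:zeros}(ii) gives $E\ll K^{-1}$, while $g^JB(\chi_0)=g/\varphi(g)$. In both cases~\eqref{eq:UE} implies~\eqref{eq:U}.

\subsection{Concluding the proof}

The terms with $n\le N^{1/2}$ contribute $O(KX^{1/2})$ to $R(\cD)$ or $R^*(\cD)$, which is negligible. In view of Theorem~\ref{thm:crit}, it remains to identify the main term. Put
$$
s(h/X)=\frac1X\sum_{n\bmod X}\lambda(n)e(hf(n)/X).
$$
By orthogonality, $M(\cD)$ or $M^*(\cD)$, according to the case, equals
\begin{equation}\label{eq:M}
\sum_{h\bmod X}s(h/X)\overline{\hD(h/X)},
\end{equation}
and the terms with $g^Jh/X\in\Z$ add up to $\sum_{m\in\cD}\rho(m)$. For any other $h$, the reduced denominator $r$ of $h/X$ divides $g^K$ but not $g^J$, so $r>P$. The number $s(h/X)$ is the mean of $e(hf(n)/X)$ over all classes, or all reduced classes, modulo $r$. Hence it is $O(P^{-\tau})$ by Lemma~\ref{lem:complete}. By~\eqref{eq:L1} and~\eqref{eq:P}, these terms contribute $O(\#\cD\,X^{-\sigma/2})$. Theorem~\ref{thm:main} follows with $\delta=\min\{\tau/6,\sigma/4\}$.

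To deduce Corollary~\ref{cor:exist}, choose $n_0$ coprime to $g$ with $f'(n_0)\ne0$. Let $j_0$ exceed twice the exponent of every prime divisor of $g$ in $f'(n_0)$, and put
$$
\cD'=\{m\in\cD:\ m\equiv f(n_0)\bmod g^{j_0}\}.
$$
This set has $\#\cA+j_0\le cK$ preassigned digits. By Hensel's lemma, each $m\in\cD'$ equals $\langle f(n)\rangle$ for some $n$ coprime to $g$. Thus $M^*(\cD')\ge\#\cD'\gg\#\cD$, and~\eqref{eq:prime} gives $R^*(\cD')\gg\#\cD$. Each term of this sum is $O(KX^{1-1/d})$, and the corollary follows.

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

\subsection{Preparations}

The first lemma is a form of the classical estimate for Lebesgue constants.

\begin{lemma}\label{lem:leb}
For every integer $T\ge1$ and real $\beta$,
$$
\sum_{h\bmod T}|D_T(\beta+h/T)|\le\frac54+\frac2\pi\log T.
$$
\end{lemma}

\begin{proof}
The sum is $1$ if $T=1$ or $T\beta\in\Z$. So we may take $T\ge2$ and $\beta=x/T$ with $0<x<1$. The squares of the summands add up to $1$, and hence $h=0$ and $h=T-1$ together contribute at most $\sqrt2$. By the convexity of $1/\sin$, the remaining terms contribute at most
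\begin{align*}
\int_{x+1/2}^{x+T-3/2}\frac{dy}{T\sin(\pi y/T)}
&=\frac1\pi\log\left(\cot\frac{\pi(x+1/2)}{2T}\cot\frac{\pi(3/2-x)}{2T}\right)\\
&\le\frac1\pi\log\frac{16T^2}{3\pi^2}.
\end{align*}
Finally, $\sqrt2+\pi^{-1}\log(16/(3\pi^2))<5/4$.
\end{proof}

The next lemma contains~\eqref{eq:L1} as the case $L=K$.

\begin{lemma}\label{lem:L1}
Suppose that $\cI=[i,i+L)\subseteq[0,K)$ contains at most $tL$ elements of $\cA$, and let $G(\theta)=\prod_{j\in\cI\setminus\cA}D_g(g^{j-i}\theta)$. Then, uniformly in $\beta$,
$$
\sum_{h\bmod g^L}\left|G(\beta+hg^{-L})\right|\ll g^{\kappa(t)L},\qquad
\int_0^1|G(\theta)|\,d\theta\ll g^{(\kappa(t)-1)L}.
$$
\end{lemma}

\begin{proof}
The $k\le tL$ elements of $\cA\cap\cI$ separate the other positions of $\cI$ into runs of lengths $\ell_0,\ldots,\ell_k\ge0$. We remove positions starting from the lowest.

If the lowest position lies in $\cA$, then $G(\theta)=G_1(g\theta)$, where $G_1$ is attached to the other $L-1$ positions. The sum for $G$ is then $g$ times a sum of the same shape for $G_1$.

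If the lowest $\ell$ positions lie outside $\cA$, then $G(\theta)=D_{g^\ell}(\theta)G_1(g^\ell\theta)$, where $G_1$ is attached to the other $L-\ell$ positions. The second factor depends only on $h$ modulo $g^{L-\ell}$, and the sum of the first over such a class is bounded by Lemma~\ref{lem:leb} with $T=g^\ell$.

By induction, the sum over $h$ is at most
$$
g^k\prod_{j=0}^k\left(\frac54+\frac{2\ell_j\log g}\pi\right)\le g^k\left(\frac54+\frac{2L\log g}{\pi(k+1)}\right)^{k+1}.
$$
For $B>0$ the function $(5/4+B/x)^x$ increases with $x>0$. So the last expression is at most
$$
g^{tL}\left(\frac54+\frac{2\log g}{\pi t}\right)^{tL+1}\ll g^{\kappa(t)L}.
$$
Integration over $0\le\beta\le g^{-L}$ gives the second bound.
\end{proof}

\begin{lemma}\label{lem:farey}
Let $\cJ\subseteq[0,K)$ be an interval.
\begin{itemize}
\item[(i)] If some $L$ consecutive positions of $\cJ$ include at most $tL$ elements of $\cA$, and $Q^2\le g^L$, then for all real $\beta$,
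$$
\sum_{\alpha\in\cF(Q)}\Phi_\cJ(\alpha+\beta)\ll g^{\kappa(t)L}.
$$
\item[(ii)] If $\#(\cJ\setminus\cA)\ge K/4$, $\gcd(a,q)=1$ and $q$ divides no power of $g$, then
$$
\Phi_\cJ(a/q)\le\exp\left(-2K/(gq^2)\right).
$$
\end{itemize}
\end{lemma}

\begin{proof}
For~(i), let the positions be $[i,i+L)$ and let $G$ be as in Lemma~\ref{lem:L1}, so that $\Phi_\cJ(\theta)\le|G(g^i\theta)|$. Multiplication by $g^i$ permutes $\cF(Q)$ modulo $1$, so the points $g^i(\alpha+\beta)$ are $g^{-L}$-spaced modulo $1$. By the Sobolev--Gallagher inequality~\cite[Lemma~1.2]{Mon}, the sum is at most
$$
g^L\int_0^1|G(\theta)|\,d\theta+\int_0^1|G'(\theta)|\,d\theta.
$$
As $G$ is a trigonometric polynomial of degree less than $g^L$, Bernstein's inequality in $L^1$~\cite[Chapter~X]{Zyg} bounds the second term by $2\pi$ times the first. Now Lemma~\ref{lem:L1} applies.

For~(ii), we use $\|g^ja/q\|\ge1/q$ and
$$
|D_g(x)|\le\frac{g-2+2\cos(\pi\|x\|)}g\le1-\frac{8\|x\|^2}g.
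$$
Each factor of $\Phi_\cJ(a/q)$ is thus at most $\exp(-8/(gq^2))$.
\end{proof}

\subsection{Concluding the proof}

Put $T=H/g^J=g^{K-6J}$. For $\alpha\in\cF(P)$ and $m\in\Z$, define
$$
C_\alpha(m)=\frac1T\sum_{0\le h<T}\nu(m+g^Jh)\,e\left(\alpha(m+g^Jh)\right).
$$
This is the average in~(C) with $\cI=[m,m+H)$ and $b=m$. We first show that $\nu$ may be replaced by
$$
\nu^\sharp(m)=\sum_{\alpha\in\cF(P)}C_\alpha(m)e(-\alpha m).
$$
We have $\widehat{\nu^\sharp}=\widehat\nu\,W$, where
$$
W(\theta)=\sum_{\alpha\in\cF(P)}D_T\left(g^J(\alpha-\theta)\right).
$$
The points $g^J\alpha$ are $P^{-2}$-spaced modulo $1$. So at most one $\alpha$ has $\|g^J(\alpha-\theta)\|<1/(2P^2)$, and the others contribute at most $P^4/T\le g^{-J}$ in total. In particular $W(\theta)\ll1$.

Suppose that $\|r\theta\|\le P/X$ for some $1\le r\le P$. As $P=2^J$, the integer $r$ is the product of a divisor of $g^J$ and an integer coprime to $g$. Hence some $\alpha\in\cF(P)$ satisfies
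$$
\|g^J(\alpha-\theta)\|\le g^JP/X<1/(2P^2).
$$
Its term in $W(\theta)$ is $1+O(HP/X)$, and therefore $W(\theta)=1+O(g^{-J})$. For such $\theta$ we use the bound $\widehat\nu(\theta)\ll KX$ from~(A), and for all other $\theta$ we use~(B). This gives
$$
\widehat\nu(\theta)(1-W(\theta))\ll KX^{1-\sigma}
$$
for every $\theta$. By Parseval's identity and~\eqref{eq:L1},
\begin{equation}\label{eq:sharp}
\sum_{m\in\cD}\nu(m)=\sum_{m\in\cD}\nu^\sharp(m)+O\left(K\,\#\cD\,X^{-\sigma/2}\right).
\end{equation}

Next we observe that $C_\alpha(m)$ hardly depends on the middle digits of $m$. Let $\cJ=[J,K-10J)$, and let $m^\circ$ be obtained from $m\in\cD$ by changing its digits in $\cJ$ to zeros. Then $m\equiv m^\circ\bmod g^J$ and $0\le m-m^\circ<g^{K-10J}$. The sums defining $C_\alpha(m)$ and $C_\alpha(m^\circ)$ differ only by terms from $[m^\circ,m)$ and $[m^\circ+H,m+H)$, so~(A) gives
$$
C_\alpha(m)-C_\alpha(m^\circ)\ll Kg^{K-10J}/T=Kg^{-4J}.
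$$
Let $\cD_0$ be the set of $m\in\cD$ with $m^\circ+H\le X$. At most $H$ elements of $\cD$ lie outside $\cD_0$, and $C_\alpha(m)\ll Kg^J$ by~(A). Since $\#\cF(P)\le g^{2J}$, it follows that
\begin{equation}\label{eq:D0}
\sum_{m\in\cD}\nu^\sharp(m)=\sum_{\alpha\in\cF(P)}\sum_{m\in\cD_0}C_\alpha(m^\circ)e(-\alpha m)+O\left(KXg^{-2J}\right).
\end{equation}
The sum of $\rho$ over $\cD\setminus\cD_0$ is also $O(Xg^{-2J})$. These errors are admissible, because $\#\cD\ge X^{1-c}$ and $c\le\sigma/2\le\gamma/2$.

Among the elements $m\in\cD_0$ with a given $m^\circ$, the value $\rho(m)$ is constant and the mean of $e(-\alpha m)$ has absolute value $\Phi_\cJ(\alpha)$. By~(C), the double sum in~\eqref{eq:D0} therefore equals
\begin{equation}\label{eq:Sigma}
\left(1+O(K^{-1}+\Sigma)\right)\sum_{m\in\cD_0}\rho(m),\qquad
\Sigma=\sum_{\substack{a/q\in\cF(P)\\ q>1}}q^{-\tau}\Phi_\cJ(a/q).
\end{equation}

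We have $\#\cJ\ge K/2$ and $\#\cA\le K/4$. By Lemma~\ref{lem:farey}(ii), the terms of $\Sigma$ with $q\le K^{1/3}$ contribute $O(K^{-1})$. The others lie in dyadic ranges $Q/2<q\le Q$ with $K^{1/3}\le Q\le P$. Let $L$ be the least integer with $g^L\ge Q^2$. Then $L\le2J\le K/20$, so $\cJ$ contains at least $K/(4L)$ disjoint intervals of length $L$. One of them has at most $4cL$ elements of $\cA$. By Lemma~\ref{lem:farey}(i), the range contributes
$$
\ll Q^{-\tau+2\kappa(4c)}\le Q^{-\tau/2}.
$$
Thus $\Sigma\ll K^{-\tau/6}$, and Theorem~\ref{thm:crit} follows from~\eqref{eq:sharp}, \eqref{eq:D0} and~\eqref{eq:Sigma}.

\section{Proof of Theorem~\ref{thm:squares}}

\subsection{Preparations}

\begin{lemma}\label{lem:window}
If $0<t<1$ and $\#\cA\le tK/(2-t)$, then $\Delta(\cA)\le t$.
\end{lemma}

\begin{proof}
Suppose that, for some $L\le K$, every interval of $L$ positions has more than $tL$ elements of $\cA$. Let $j=\lfloor K/L\rfloor\ge1$ and write $K=(j+1-t)L+x$. Cutting $[0,jL)$ into $j$ intervals, we get $\#\cA>jtL$. The interval $[K-L,K)$ shares $tL-x$ positions with $[0,jL)$, so also $\#\cA>jtL+x$. We use the first bound if $x\le0$ and the second if $x>0$. In both cases
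$$
\frac{\#\cA}K>\frac{jt}{j+1-t}\ge\frac t{2-t},
$$
which is a contradiction.
\end{proof}

For the rest of the proof let $N=X^{1/2}$ and
$$
S(\theta)=\sum_{\substack{1\le n<N\\ \gcd(n,g)=1}}2n\,e(\theta n^2),\qquad v(\beta)=\sum_{0\le m<X}e(\beta m).
$$
We now write $s(a/q)$ for the mean value of the periodic function that equals $e(an^2/q)$ when $\gcd(n,g)=1$ and vanishes otherwise.

\begin{lemma}\label{lem:approx}
Let $\gcd(a,q)=1$ and $q=q_1q_2$, where $q_1$ divides a power of $g$ and $\gcd(q_2,g)=1$. Then $s(a/q)\ll q^{-1/2}$, and $s(a/q)=0$ unless $q_1\mid g^3$. Moreover, for $q\le N$, $|\beta|\le1/(qN)$ and any $\varepsilon>0$,
$$
S(a/q+\beta)=s(a/q)v(\beta)+O\left(X^{3/4+\varepsilon}\right).
$$
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $s(a/q)$ is a product of local means. Those at the primes dividing $q_2$ form a normalised Gauss sum, which is $O(q_2^{-1/2})$. If $p\mid g$ and $p^j$ exactly divides $q$, with $j\ge4$, the factor at $p$ is a multiple of the sum of $e(a'n^2/p^j)$ over the units $n$ modulo $p^j$, where $p\nmid a'$. Replacing $n$ by $n+p^{j-2}x$ multiplies the summand by $e(2a'nx/p^2)$. Averaging over $x$ modulo $p^2$ shows that the sum is zero. This proves the first two assertions.

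By~\cite[Theorem~4.1]{Vau},
\begin{align*}
\sum_{n\le y}e\left((a/q+\beta)n^2\right)={}&\frac1q\sum_{n\bmod q}e(an^2/q)\int_0^ye(\beta x^2)\,dx\\
&+O\left(q^{1/2+\varepsilon}(1+y^2|\beta|)^{1/2}\right).
\end{align*}
For each $k\mid g$ we apply this with $y/k$, $k^2\beta$ and the reduced form of $k^2a/q$. M\"obius inversion then gives, for $y\le N$,
$$
\sum_{\substack{n\le y\\ \gcd(n,g)=1}}e\left((a/q+\beta)n^2\right)=s(a/q)\int_0^ye(\beta x^2)\,dx+O\left(N^{1/2+\varepsilon}\right).
$$
The last assertion follows by partial summation, since
$$
\int_0^N2x\,e(\beta x^2)\,dx=\int_0^Xe(\beta u)\,du=v(\beta)+O(1)
$$
for $|\beta|\le1/2$.
\end{proof}

\subsection{Concluding the proof of the asymptotic formula}

By Lemma~\ref{lem:window} we may assume that $\Delta(\cA)\le t$. Then $\#\cA\le tK\le K/4$. Put $\eta=1/2-2\kappa(t)>0$ and $\Phi=\Phi_{[0,K)}$.

A reduced fraction $a/q$ with $q\le Q$ and $s(a/q)\ne0$ is congruent modulo $1$ to $b/g^3+\alpha$, with $0\le b<g^3$ and $\alpha\in\cF(Q)$. For $1\le Q\le N$, the least $L\ge1$ with $g^L\ge Q^2$ is at most $K$. So the definition of $\Delta(\cA)$ allows us to use Lemma~\ref{lem:farey}(i), and we find that
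\begin{equation}\label{eq:dyadic}
\sum_{Q/2<q\le Q}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}|s(a/q)|\,\Phi(a/q+\beta)\ll Q^{-\eta}
\end{equation}
uniformly in $\beta$.

The left-hand side of~\eqref{eq:squares} is $\int_0^1S(\theta)\overline{\hD(\theta)}\,d\theta$. In the Farey dissection of order $\lfloor N\rfloor$, the arc around $a/q$ has the form $a/q+I_{a,q}$, where
$$
\left[-\frac1{2qN},\frac1{2qN}\right]\subseteq I_{a,q}\subseteq\left[-\frac1{qN},\frac1{qN}\right].
$$
By Lemma~\ref{lem:approx} with $\varepsilon=\eta/4$ and by~\eqref{eq:L1}, the integral equals
$$
\sum_{q\le N}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}s(a/q)\int_{I_{a,q}}v(\beta)\overline{\hD(a/q+\beta)}\,d\beta+O\left(\#\cD\,X^{-\eta/4}\right).
$$
Since $\int_0^1|v(\beta)|\,d\beta\ll K$, it follows from~\eqref{eq:dyadic} that the terms with $q>X^{1/10}$ contribute $O(K\,\#\cD\,X^{-\eta/10})$.

For $q\le X^{1/10}$ we extend the integration to $[-1/2,1/2]$. On the added range $|v(\beta)|\le qN$, so by~\eqref{eq:L1} the total error is
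$$
\ll\sum_{q\le X^{1/10}}q^{3/2}N\,\#\cD\,X^{\kappa(t)-1}\ll\#\cD\,X^{-\eta/2}.
$$
The completed integral is exactly $\overline{\hD(a/q)}$, and we are left with
$$
\sum_{q\le X^{1/10}}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}s(a/q)\overline{\hD(a/q)}.
$$

As in~\eqref{eq:M}, the main term of~\eqref{eq:squares} is the sum of $s(a/q)\overline{\hD(a/q)}$ over the reduced fractions with $q\mid X$. By Lemma~\ref{lem:approx}, this is the sum of the terms above with $q\mid g^3$. In every other non-zero term, $q$ divides no power of $g$. Those with $q\le K^{1/3}$ contribute $O(\#\cD/K)$ by Lemma~\ref{lem:farey}(ii), and the rest contribute $O(\#\cD\,K^{-\eta/3})$ by~\eqref{eq:dyadic}. This proves~\eqref{eq:squares} with $\delta=\eta/3$.

\subsection{Sharpness}\label{sec:sharp}

We treat $f(x)=x^d$ for any $d\ge2$, which also justifies Remark~\ref{rem:limit}. Fix $0<\varepsilon<1/20$, let $K=dk$ and $u=\lceil(1/2+\varepsilon)k\rceil$, and take
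$$
\cA=[0,u)\cup[k+d,2u),
$$
with $z_0=1$ and all other $z_j=0$. Then $\#\cA/K\to(1+6\varepsilon)/(2d)$ as $k\to\infty$. Each $m\in\cD$ is coprime to $g$, so it has $O(1)$ roots of order $d$ modulo $X$. Hence $M(\cD)\ll\#\cD$.

On the other hand, let $n=1+g^ub$ with $g^{k-u-1}\le b<g^{k-u}$. Then $n^d<X$ and
$$
n^d\equiv1+dg^ub\bmod g^{2u},\qquad 1+dg^ub<g^{k+d},
$$
so $n^d\in\cD$. These $n$ are coprime to $g$, and they give
$$
R(\cD)\gg g^{k-u}g^{(d-1)k}=g^{2u-k-d}\,\#\cD\gg X^{2\varepsilon/d}\,\#\cD.
$$
Thus~\eqref{eq:int} fails for these sets, and for $d=2$ so does~\eqref{eq:squares}.

It remains to bound $\Delta(\cA)$ when $d=2$, for which we use the intervals $[K-L,K)$. If $L\le K-2u$, this interval misses $\cA$. If $K-2u<L\le K-u$, it has at most $2\varepsilon k\le L/4$ elements of $\cA$. If $L>K-u$, it has $\#\cA-(K-L)\le L\,\#\cA/K$ of them. So $\Delta(\cA)\le1/4+2\varepsilon$ for large $k$. Since $\varepsilon$ can be arbitrarily small, Theorem~\ref{thm:squares} is proved.

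\end{document}
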